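# Almost-Exact Matching of Neighborhoods for Testing Planar Graphs of Unbounded Degree

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how much local information is needed to recover a planar graph with arbitrary degrees, up to isomorphism and $\varepsilon n$ edge changes. Neighborhoods of radius $\mathrm{poly}(1/\varepsilon)$ suffice, for planar graphs and for every class with an excluded minor. Sampling this information is nevertheless expensive. The worst-case number of queries needed to test a property of $n$-vertex planar graphs is $n/\log^{(\Theta(1/\varepsilon))}n$, where $\log^{(r)}$ is the $r$-fold iterated logarithm. Thus every property is testable with $o(n)$ queries, but the polylogarithmic bounds known for forests and outerplanar graphs already fail at treewidth two. Even testing isomorphism to a fixed planar graph can require $n^{1/2-o(1)}$ queries. The positive results come from matching graphs almost exactly on counts of the subgraphs in their neighborhoods.

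## 1 INTRODUCTION

A planar graph of bounded degree is determined, up to $\varepsilon n$ edge changes, by the frequencies of its constant-radius neighborhoods (Newman and Sohler, 2013). These frequencies are easy to sample, so every property of such graphs can be tested with a number of queries independent of $n$. Many sparse networks have hubs, however. Then a single neighborhood can contain most of the graph, and no two neighborhoods need be isomorphic.

We study what remains of this theorem without the degree bound. There are two questions. Do constant-radius neighborhoods still determine the graph approximately? Can every property still be tested with few queries, say $\mathrm{polylog}(n)$? Both answers are yes for forests and outerplanar graphs (Kusumoto and Yoshida, 2014; Babu et al., 2016). To our knowledge, both questions have remained open for planar graphs.

We answer both. First, *constant-radius neighborhoods approximately determine every graph in a class with an excluded minor*, even if only most neighborhoods can be matched. Second, *every property of such graphs is testable with $n/\log^{(O(1/\varepsilon))}n$ queries*. Third, *this bound is optimal for planar graphs*, up to the constant in the number of iterations of the logarithm.

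Our approach resembles an idea of Awan et al. (2020), developed for causal inference on networks. They treat units with isomorphic neighborhoods as interchangeable. Since such units are rare, they describe a neighborhood by its subgraph counts and match almost exactly, discarding the features that matter least. We borrow their terminology for whole graphs. We discard a small set of edges, count the subgraphs that remain around each vertex, and match two graphs on those counts.

A small example shows where planar graphs differ from outerplanar ones. Join two hubs by many paths of length two. Separating the hubs now costs a constant fraction of the edges. Hubs can therefore be organized into a hierarchy that survives a small number of edits. About $1/\varepsilon$ levels can survive $\varepsilon n$ edits, and each level accounts for one logarithm in our bounds.

Section 2 gives the model and the positive results. Section 3 constructs the hard instances, and Section 4 combines the bounds for planar graphs. All proofs are in the appendix.

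### 1.1 Related Work

Three lines of work are relevant.

The first concerns bounded degree. Benjamini et al. (2010) showed that minor-closed properties are testable, and Hassidim et al. (2009) introduced partition oracles. Newman and Sohler (2013) proved that all properties of hyperfinite graphs are testable by comparing counts of small pieces. Levi and Ron (2015), Kumar et al. (2021), and Basu et al. (2022) obtained stronger quantitative bounds. All of these results depend on the maximum degree.

The second removes the degree bound and is closest to ours. Kusumoto and Yoshida (2014) gave polylogarithmic testers for all properties of forests, and an $\Omega(\sqrt{\log n})$ lower bound for forest isomorphism. Babu et al. (2016) proved both local determination and polylogarithmic testability for outerplanar and $k$-edge-outerplanar graphs. Ito (2016) treated a class of scale-free graphs. For general planar graphs, constant-query testers are known for particular kinds of properties, including bipartiteness, subgraph-freeness, and monotone properties (Czumaj et al., 2019; Czumaj and Sohler, 2019; Esperet and Norin, 2022). We know of no earlier $o(n)$ upper bound for all properties, and of no earlier polynomial lower bound under a planarity promise.

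Finally, shotgun assembly asks for *exact* recovery of a *random* graph from its neighborhoods (Mossel and Ross, 2019; Huang and Tikhomirov, 2021; Johnston et al., 2022; Chen, 2026). Our first result is an approximate, worst-case counterpart.

We borrow several tools and reprove them in the form we need:

- Contraction along heavy edges is due to Czygrinow et al. (2008). Levi and Ron (2015) use a randomized form of it.
- Separating vertices of high and low degree follows Kusumoto and Yoshida (2014).
- The count of distinct neighborhoods in Lemma 3 is standard (see Gajarský et al., 2017).
- Lemma 1 adapts the classical argument for subtracting a set from a bijection (see Doyle and Conway, 1994).
- Hard properties built from limited independence go back to Goldreich et al. (1998), and our birthday argument follows Goldreich (2019).

## 2 METHODOLOGY

### 2.1 Problem Statement

Graphs are finite and simple, with $v(G)$ vertices and $e(G)$ edges. We write $\sqcup$ for disjoint union and $kG$ for $k$ disjoint copies of $G$. The *$R$-ball* of a vertex is the subgraph induced by the vertices within distance $R$ of it, rooted at that vertex. Logarithms are in base two unless marked otherwise.

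Let $c(G,H)$ be the largest number of edges in a graph isomorphic to a subgraph of both $G$ and $H$. Define
$$d(G,H)=e(G)+e(H)-2c(G,H).$$
If $v(G)=v(H)$, this is the least number of edge insertions and deletions that make $G$ isomorphic to $H$. Adding isolated vertices does not change $d$, so the triangle inequality holds for graphs of arbitrary orders.

**A0: Excluded Minor.** The graph $G$ belongs to a minor-closed class $\mathcal C$ that does not contain all graphs. By Mader (1967), there is an integer $a\ge1$ such that $e(F)\le a\,v(F)$ for all $F\in\mathcal C$. For planar graphs, $a=3$. Repeatedly removing a vertex of minimum degree orders the vertices of any $F\in\mathcal C$ so that each has at most $2a$ later neighbors.

**A1: Query Access.** The graph $G$ has vertex set $\{1,\dots,n\}$. A query asks for the degree of a vertex, for its $i$th neighbor, or whether two vertices are adjacent. Our algorithms use only the first two kinds, while our lower bounds allow all three. We count queries and do not restrict computation.

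A *property* $\mathcal P$ is a set of graphs closed under isomorphism. We call $G$ *$\varepsilon$-far* from $\mathcal P$ if $d(G,F)>\varepsilon n$ for all $n$-vertex $F\in\mathcal P$. An *$\varepsilon$-tester* accepts inputs in $\mathcal P$ and rejects $\varepsilon$-far inputs, in each case with probability at least $2/3$.

### 2.2 Framework

Suppose that $G$ and $H$ have the same balls, and cut both into pieces by the same randomized local rule. Each subgraph then appears as a piece equally often in $G$ and in $H$, in expectation. With bounded degrees there are few possible pieces, so the counts concentrate and the pieces can be matched.

With unbounded degrees, every piece may be unique, and concentration fails. We restore it by taking many copies of both graphs. The following inequality then removes the copies.

**Proposition 1 (Approximate Cancellation).** *For all graphs $G,H$ and all integers $k\ge1$,*
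$$d(G,H)\le 4\left(\frac{d(kG,kH)}{k}\right)^{1/3}\bigl(e(G)+e(H)\bigr)^{2/3}.$$

The bound is uniform in $k$ and makes no assumption on the graphs. It yields our answer to the first question.

**Proposition 2 (Neighborhoods Determine the Graph).** *Let $G$ be an $n$-vertex graph satisfying A0, let $H$ be any graph with $e(H)\le e(G)$, and let $R\ge2$ be an integer. Suppose that all but $\delta n$ vertices of $G$ can be matched to distinct vertices of $H$ with isomorphic $R$-balls. Then*
$$d(G,H)\le 8an\left(\delta+2R^{-1/(9a)}\right)^{1/3}.$$

If both graphs lie in $\mathcal C$ and have $n$ vertices, the condition on edges can be met by exchanging their roles. If they have the same multiset of $R$-balls, it holds automatically, and $H$ need not lie in $\mathcal C$. In that case $R=(1/\varepsilon)^{O_a(1)}$ gives $d(G,H)\le\varepsilon n$ for $\varepsilon\le1/2$. Appendix B shows that a radius of order $1/\varepsilon$ is necessary.

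### 2.3 Learning a Graph via Subgraph Counts

Proposition 2 does not give a fast algorithm, since reading one ball may take linearly many queries. We instead describe the hubs by counting the small subgraphs attached to them.

Fix $\varepsilon\in(0,1]$. Put $h=\lceil 8a/\varepsilon\rceil$, and choose an integer $R\ge2$ with $2aR^{-1/(9a)}\le\varepsilon/4$. Define
$$D_i=\left\lfloor\log^{(2(h-i)+1)}n\right\rfloor,\qquad 0\le i\le h.$$
The procedure has four steps.

1. Choose $i$ uniformly from $\{0,\dots,h-1\}$, and set $D=D_i$ and $D'=D_{i+1}$. Call a vertex *light* if its degree is at most $D$, and a *hub* if its degree exceeds $D'$.
2. Partition the subgraph induced by the light vertices into connected pieces, using the radius-$R$ rule of Lemma 2 in the appendix. The partition is evaluated only where it is needed.
3. The *pattern* of a piece consists of the piece, its neighboring hubs, and its edges to those hubs. Hubs keep their names, while the vertices of the piece are anonymous. Sample $q=\lceil MD^3\rceil$ vertices independently and uniformly, where
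$$M=n\,2^{D^{2R+4}}/D'.$$
Let $\hat p_\sigma$ be the fraction of sampled vertices that lie in a piece with pattern $\sigma$.
4. Let $|\sigma|$ be the number of light vertices in $\sigma$. Output the graph $\widehat G$ made of $\lfloor n\hat p_\sigma/|\sigma|\rfloor$ copies of each observed pattern, identifying hubs that have the same name.

**Proposition 3 (Learning).** *Assume A0 and A1, and let $n$ be sufficiently large in terms of $a$ and $\varepsilon$. The procedure makes at most $n/\log^{(2h+1)}n$ queries, and*
$$\mathbb E\,d(G,\widehat G)\le\varepsilon n.$$

The random choice in the first step finds a wide range of degrees that accounts for few edges. After those edges are discarded, the hubs are so few that the number of distinct patterns is $o(n)$.

**Extensions.** By the triangle inequality, $\widehat G$ estimates the distance from $G$ to every property simultaneously, with expected additive error at most $\varepsilon n$. Running the procedure on two inputs estimates their distance from each other. In particular, isomorphism of two unknown graphs in $\mathcal C$ is testable with $o(n)$ queries.

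## 3 HARD INSTANCES

We now hide almost $n$ bits in a planar graph, in such a way that its approximate isomorphism type retains a constant fraction of them.

Fix an integer $h\ge2$ and let $n$ be large. Let $N_h$ be the least power of two that is at least $4h\log n$. For $i=h-1,\dots,1$, let $N_i$ be the least power of two that is at least $4h\log N_{i+1}$. Then $2\le N_1<\dots<N_h$ and $N_1=O_h(\log^{(h)}n)$. Put
$$K=2^{2N_1+1}\le\bigl(\log^{(h-1)}n\bigr)^{O_h(1)}.$$
Let $m$ be the largest even integer with $(h+2)KN_hm\le n$, and put $N=mN_h$. For large $n$,
$$(h+2)KN\le n\le2(h+2)KN. \tag{1}$$

**The skeleton.** Take a rooted forest with $m$ trees and levels $1,\dots,h$. The roots are at level $h$, and each node at level $i+1$ has $N_{i+1}/N_i$ children. Each level-one node $u$ owns $N_1$ *slots* $(u,j)$, for $1\le j\le N_1$. A level-$i$ node thus has $N_i$ slots below it, and there are $N$ slots in all. For $i<h$, give the edge from a level-$i$ node to its parent weight $KN_i$.

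**The hidden bits.** Let $x\in\{0,1\}^N$ be indexed by slots. For each slot $(u,j)$, attach $K/w$ new leaves to $u$ by edges of weight
$$w=2^{2j+x_{u,j}}.$$
The leaf edges of a slot have total weight $K$, whatever its bit.

**The graph.** Replace every edge of weight $w$ by $w$ internally disjoint paths of length two. Add isolated vertices to reach $n$ vertices, and call the result $G_x$.

There are $hKN$ subdivision vertices, at most $KN/4$ leaves, and at most $N$ skeleton nodes, so (1) leaves enough room. Every block of $G_x$ that contains an edge is a copy of some $K_{2,w}$. The graph is bipartite, planar (indeed 2-outerplanar), and has treewidth two.

Let $\Gamma$ be the automorphism group of the rooted skeleton. It acts on slots by $(u,j)\mapsto(\gamma u,j)$, and hence on words. Write $\mathrm{Ham}$ for Hamming distance.

**Proposition 4 (Edits Preserve Most Bits).** *We have $|\Gamma|\le2^{N/4}$. For all $x,y\in\{0,1\}^N$, some $\gamma\in\Gamma$ satisfies*
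$$\mathrm{Ham}(\gamma x,y)\le 8\,d(G_x,G_y)/K.$$

The first statement says that symmetry hides only part of the information in $x$. The second says that nearby graphs have nearby words, up to that symmetry.

### 3.1 Instance 1: A Property with Nearly Linear Complexity

**Proposition 5.** *Let $r\ge1$ be an integer and let $0<\varepsilon\le1/(400(r+4))$. There is a property for which every $\varepsilon$-tester needs more than $n/\log^{(r)}n$ queries, for all sufficiently large $n$. This holds even when inputs are promised to be planar with treewidth two.*

The property consists of the graphs $G_x$ whose words lie in a suitable linear code.

### 3.2 Instance 2: Isomorphism to a Known Graph

**Proposition 6.** *Let $\varepsilon=1/4000$. For all sufficiently large $n$, there is an $n$-vertex planar graph $G^*$ for which $\varepsilon$-testing isomorphism to $G^*$ requires at least $\sqrt n/(\log n)^{17}$ queries. This holds even when inputs are promised to be planar with treewidth two.*

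Two skeleton levels suffice here. They give polynomially many components of polylogarithmic size that are pairwise far apart.

## 4 APPLICATION

We can now answer the second question. Let $Q(n,\varepsilon)$ be the maximum, over all properties, of the number of queries needed by the best $\varepsilon$-tester on $n$-vertex planar inputs.

**Proposition 7 (Testing All Properties of Planar Graphs).** *For every $0<\varepsilon\le1/2000$ and all sufficiently large $n$,*
$$\frac{n}{\log^{(\lfloor 1/(2000\varepsilon)\rfloor)}n}\;<\;Q(n,\varepsilon)\;\le\;\frac{n}{\log^{(\lceil300/\varepsilon\rceil)}n}.$$
*For any class satisfying A0, the upper bound holds with $100a$ in place of $300$.*

A sublinear tester therefore always exists. However, no fixed iterated logarithm describes the saving for all $\varepsilon$. For example, once $\varepsilon$ is a sufficiently small constant, some property needs more than $n/\log\log\log n$ queries.

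## 5 DISCUSSION

The two parts of the Newman–Sohler theorem behave differently when degrees are unbounded. The structural part survives: matching most neighborhoods of constant radius forces two planar graphs to be nearly isomorphic. The algorithmic part survives only with a query bound slightly below linear.

We have not optimized the constants in Proposition 7 or the exponents in Proposition 2, and we make no claim about running time. For the particular problem of planar isomorphism testing, our bounds leave a gap between $n^{1/2-o(1)}$ and $o(n)$. It would also be interesting to characterize the minor-closed classes in which every property has a polylogarithmic tester.

# Appendix

## A Proofs from the Paper

### A.1 Proof of Proposition 1

We first show that a common summand can be removed at no cost.

**Lemma 1.** *For all graphs $F,G,H$, we have $d(G,H)\le d(F\sqcup G,F\sqcup H)$.*

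*Proof.* Add isolated vertices so that $v(G)=v(H)$, and take the three vertex sets to be disjoint. Let
$$\pi:V(F)\cup V(G)\to V(F)\cup V(H)$$
be a bijection that preserves $c(F\sqcup G,F\sqcup H)$ edges.

Starting from $v\in V(G)$, apply $\pi$ until the result lies in $V(H)$, and call that vertex $\pi'(v)$. The process terminates because $\pi$ is injective and $v$ is not in its image. For the same reason, different starting vertices have disjoint trajectories. Hence $\pi'$ is a bijection.

Now start from an edge $uv$ of $G$. Apply $\pi$ to the pair, and repeat for as long as the result is an edge of $F$. If the final pair is an edge of $H$, it equals $\{\pi'(u),\pi'(v)\}$, so $\pi'$ preserves $uv$. Otherwise the last application sends an edge of $F\sqcup G$ to a non-edge.

Trajectories of different edges are disjoint. Thus $\pi'$ fails on no more edges than $\pi$ does:
$$e(G)-c(G,H)\le e(F)+e(G)-c(F\sqcup G,F\sqcup H).$$
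This rearranges to the claim. ∎

*Proof of Proposition 1.* Assume $v(G)=v(H)$, and set
$$G_0=G,\quad H_0=H,\quad \lambda_0=d(kG,kH)/k,\quad \mu_0=e(G)+e(H),\quad \theta=(\lambda_0\mu_0^2)^{1/3}.$$
We construct graphs $G_i,H_i$ of equal order and numbers $\lambda_i$. Writing $\mu_i=e(G_i)+e(H_i)$, we maintain
$$d(kG_i,kH_i)\le k\lambda_i,\qquad \lambda_i\mu_i^2\le\theta^3,\qquad d(G,H)\le\lambda_i-\lambda_0+d(G_i,H_i). \tag{2}$$
We stop as soon as $\mu_i\le\theta$.

Suppose $\mu_i>\theta$. Then $\lambda_i\le\theta$ by (2). Take an optimal bijection from $kG_i$ to $kH_i$.

For $1\le p,q\le k$, let $A_{pq}\subseteq V(G_i)$ consist of the vertices whose $p$th copy is sent into the $q$th copy of $H_i$. Let $B_{pq}\subseteq V(H_i)$ be the corresponding image. Let $F_{pq}$ be the graph on $A_{pq}$ formed by the edges that this map preserves. Define
$$s_{pq}=\#\{\text{edges of }G_i\text{ meeting }A_{pq}\}+\#\{\text{edges of }H_i\text{ meeting }B_{pq}\},$$
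$$x_{pq}=s_{pq}-2e(F_{pq}).$$

For fixed $p$, the sets $A_{pq}$ partition $V(G_i)$. For fixed $q$, the sets $B_{pq}$ partition $V(H_i)$. Hence $\sum s_{pq}\ge k\mu_i$.

A preserved edge and its image contribute nothing to $\sum x_{pq}$. Every other edge of $kG_i$ or $kH_i$ contributes at most two, and there are $d(kG_i,kH_i)$ such edges. Hence $\sum x_{pq}\le2k\lambda_i$.

Some pair $(p,q)$ therefore satisfies, with subscripts omitted,
$$s>0,\qquad x\le 2\lambda_i s/\mu_i.$$
Put $G_{i+1}=G_i-A$, $H_{i+1}=H_i-B$, and $\lambda_{i+1}=\lambda_i+x$. Then $\mu_{i+1}=\mu_i-s$.

Deleting $x$ edges in total turns $G_i$ and $H_i$ into copies of $F\sqcup G_{i+1}$ and $F\sqcup H_{i+1}$. This gives
$$d(G_i,H_i)\le x+d(G_{i+1},H_{i+1}).$$
Lemma 1, with common summand $kF$, gives
$$d(kG_{i+1},kH_{i+1})\le d(kG_i,kH_i)+kx\le k\lambda_{i+1}.$$
Finally, with $t=s/\mu_i\in(0,1]$,
$$\lambda_{i+1}\mu_{i+1}^2\le(1+2t)(1-t)^2\lambda_i\mu_i^2=(1-3t^2+2t^3)\lambda_i\mu_i^2\le\theta^3.$$
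Thus (2) is maintained. We also have $\lambda_{i+1}\le3\lambda_i\le3\theta$.

The integers $\mu_i$ strictly decrease, so the construction stops at some index $T$. Then $\lambda_T-\lambda_0\le3\theta$ and $d(G_T,H_T)\le\mu_T\le\theta$. By (2), $d(G,H)\le4\theta$. ∎

### A.2 Proof of Proposition 2

**Lemma 2.** *For each integer $R\ge2$, there is a rule that partitions any graph into connected pieces, using independent, identically distributed labels on the vertices, with the following properties.*

1. *The piece containing a vertex lies in its $R$-ball. It is determined by the labeled $R$-ball, in a manner invariant under isomorphism.*
2. *If $G\in\mathcal C$, the expected number of edges between different pieces is at most $2R^{-1/(9a)}e(G)$.*

*Proof.* Put $J=\lfloor\log_3(R/2)\rfloor$. Give each vertex a uniform priority in $[0,1]$ and $J$ fair coins. The *leader* of a piece is its vertex of least priority.

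Start with singleton pieces and perform $J$ rounds. In round $j$, every piece uses the $j$th coin of its leader. Each piece $P$ that has a neighboring piece selects the one, $P^*$, to which it sends the most edges. Ties are broken by leader priority. If $P$ shows tails and $P^*$ shows heads, then $P$ merges into $P^*$.

Every new piece is a star of old pieces. By induction, pieces after round $j$ are connected and have diameter at most $3^j-1$.

We next show that the piece of $v$ after round $j$ is determined within radius $2\cdot3^j$. Let $\rho=3^{j-1}-1$. The central old piece of the star containing $v$ lies within distance $2\rho+1$ of $v$. The old pieces adjacent to it lie within distance $3\rho+2$. Their selections and coins, and the coins of the pieces they select, are determined by the labeled old pieces of the vertices within distance $3\rho+3=3^j$. By induction, radius $3^j+2\cdot3^{j-1}\le2\cdot3^j$ suffices. Since $2\cdot3^J\le R$, this proves the first property.

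For the second, condition on the priorities and the earlier rounds. Let $W$ be the number of edges between pieces. Contracting the pieces gives a graph in $\mathcal C$. Ordering its vertices as in A0 shows that
$$W\le2a\sum_P e(P,P^*),$$
where $e(P,P^*)$ counts edges between the two pieces.

Each selection causes a merger with probability $1/4$. Two pieces cannot merge into each other, so successful selections absorb disjoint sets of edges. The expected decrease in $W$ is therefore at least $W/(8a)$. After $J$ rounds, the expected fraction of edges left between pieces is at most
$$\left(1-\frac1{8a}\right)^J\le(6/R)^{1/(8a\ln3)}\le2R^{-1/(9a)}.\qquad ∎$$

*Proof of Proposition 2.* Apply Lemma 2 to both graphs. For each connected graph $\tau$, let $g_\tau$ and $h_\tau$ be the expected numbers of pieces inducing a copy of $\tau$ in $G$ and $H$, respectively. Then
$$v(\tau)g_\tau=\sum_{v\in V(G)}\Pr(\text{the piece of }v\text{ induces }\tau),$$
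and similarly for $H$. Matched vertices contribute equal probabilities. Consequently,
$$\sum_\tau v(\tau)(g_\tau-h_\tau)_+\le\delta n.$$

If $g_\tau>0$, then $\tau\in\mathcal C$, so $e(\tau)\le a\,v(\tau)$. Put $\eta=\delta+2R^{-1/(9a)}$. By the second part of Lemma 2,
$$\sum_\tau e(\tau)\min(g_\tau,h_\tau)\ge\sum_\tau e(\tau)g_\tau-a\delta n\ge e(G)-an\eta.$$

Now partition $k$ copies of each graph independently, and match as many isomorphic pieces as possible. Only finitely many types $\tau$ occur. The law of large numbers gives
$$\liminf_{k\to\infty}c(kG,kH)/k\ge e(G)-an\eta.$$
Since $e(H)\le e(G)$, it follows that $\limsup_k d(kG,kH)/k\le2an\eta$. Proposition 1 now yields
$$d(G,H)\le4(2an\eta)^{1/3}(2an)^{2/3}=8an\eta^{1/3}.\qquad ∎$$

### A.3 Proof of Proposition 3

**Lemma 3.** *Let $G\in\mathcal C$ and $X\subseteq V(G)$. For any family of disjoint connected sets outside $X$, the number of distinct neighborhoods they have in $X$ is at most $(a+4^a)|X|+1$.*

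*Proof.* Start with the edgeless graph $Y$ on $X$, and examine the sets in turn. If a set has two neighbors in $X$ that are not yet adjacent in $Y$, join one such pair and mark the set as used.

The final graph $Y$ is a minor of $G$, so at most $a|X|$ sets are used. The neighborhood of every unused set is a clique of $Y$, possibly empty. Order $Y$ as in A0. Each vertex is the first vertex of at most $2^{2a}$ cliques, which gives the bound. ∎

*Proof of Proposition 3.* The parameters $a,\varepsilon,h,R$ are fixed. All estimates below are uniform in $G$ and $i$, because
$$D\ge D_0\to\infty,\qquad 2^{2^D}\le D'\le\log n.$$

*Discarded edges.* Let $X$ be the set of hubs, so $|X|\le2an/D'$. Form $G'$ by deleting three kinds of edges:

- Edges meeting a vertex with degree in $(D,D']$. The $h$ possible intervals are disjoint, so their expected number is at most $2an/h\le\varepsilon n/4$.
- Edges between hubs. There are at most $a|X|=o(n)$.
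- Edges between different pieces. By Lemma 2, their expected number is at most $2aR^{-1/(9a)}n\le\varepsilon n/4$.

Thus
$$\mathbb E\,d(G,G')\le\varepsilon n/2+o(n). \tag{3}$$
Apart from isolated vertices, $G'$ is the union of the patterns of its pieces, glued along the hubs.

*Number of patterns.* An $R$-ball in the light subgraph has at most $s=D^{R+1}$ vertices. A piece therefore has at most $s$ vertices and at most $sD$ neighboring hubs. For a fixed set of neighboring hubs, the number of possible patterns is at most
$$s\,2^{s^2+s^2D}\le2^{3s^2D}.$$
Add one extra outcome for sampled vertices that are not light. By Lemma 3, the total number of outcomes is at most
$$\left((a+4^a)\frac{2an}{D'}+1\right)2^{3D^{2R+3}}+1\le M$$
for large $n$.

*Matching the counts.* Condition on $i$ and on all vertex labels. Let $p$ be the distribution of the outcome for a uniform vertex, and let $\hat p$ be its empirical distribution. By Cauchy–Schwarz,
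$$\mathbb E\|\hat p-p\|_1\le\sum_\sigma\sqrt{p_\sigma/q}\le\sqrt{M/q}\le D^{-3/2}.$$

The graph $G'$ has $n_\sigma=np_\sigma/|\sigma|$ pieces of pattern $\sigma$, while $\widehat G$ has $\hat n_\sigma=\lfloor n\hat p_\sigma/|\sigma|\rfloor$. Match hubs by name, and match $\min(n_\sigma,\hat n_\sigma)$ pieces of each pattern. A pattern has at most $D|\sigma|$ edges, so
$$d(G',\widehat G)\le D\sum_\sigma|\sigma|\,|n_\sigma-\hat n_\sigma|\le Dn\|\hat p-p\|_1+DsM.$$
The expectation is at most $nD^{-1/2}+D^{R+2}M$. This is $o(n)$, since $M\le n\,2^{D^{2R+4}-2^D}$. Together with (3), it proves the error bound.

*Queries.* The vertex labels can be drawn in advance without queries. To find the pattern of a light vertex, explore its $R$-ball in the light subgraph. For each vertex of the ball, query all its neighbors and their degrees. This costs at most $s(2D+1)\le3D^{R+2}$ queries. Since $q\le2MD^3$, the total is at most
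$$6MD^{R+5}\le\frac{n}{2D}\le\frac{n}{\log^{(2h+1)}n}$$
for large $n$. ∎

### A.4 Proof of Proposition 4

*Proof.* An element of $\Gamma$ is specified by a permutation of the roots and a permutation of the children of each node.

There are $N/N_i$ nodes at level $i$. They form sibling groups of a common size $b_i$, where $b_h=m\le n$ and $b_i\le N_{i+1}$ for $i<h$. By construction, $\log b_i\le N_i/(4h)$. Hence
$$\log|\Gamma|\le\sum_{i=1}^h\frac N{N_i}\log b_i\le\frac N4.$$
The same calculation shows that a single tree has at most $2^{N_h/4}$ automorphisms.

Now put $\Delta=d(G_x,G_y)$, and let $\pi$ be an optimal bijection. Call a vertex $v$ *clean* if $\pi$ maps its neighborhood in $G_x$ onto the neighborhood of $\pi v$ in $G_y$. At most $2\Delta$ vertices are not clean.

For a pair $f$ of vertices, let $w_x(f)$ count the vertices of $G_x$ whose neighborhood is exactly $f$. Every node of the weighted forest has degree at least four in $G_x$. Thus $w_x(f)$ is the weight of $f$ if $f$ is an edge of that forest, and is zero otherwise.

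A clean vertex and its image contribute equally to $w_x(f)$ and $w_y(\pi f)$. Any other vertex and its image each contribute to at most one count. Therefore
$$\sum_f|w_x(f)-w_y(\pi f)|\le4\Delta.$$

Call an edge $f$ of the weighted forest of $x$ *lost* if $w_y(\pi f)\ne w_x(f)$. All nonzero weights are powers of two, so a lost edge contributes at least $w_x(f)/2$ to this sum. The lost edges have total weight at most $8\Delta$.

Call a slot $(u,j)$ *intact* if at least one of its leaf edges is not lost and no edge on the path from $u$ to its root is lost. A skeleton edge of weight $w$ lies above exactly $w/K$ slots. A slot whose leaf edges are all lost accounts for weight $K$. Hence at most $8\Delta/K$ slots fail to be intact.

Suppose $(u,j)$ is intact. In the weighted forest of $y$, the vertex $\pi u$ meets an edge of weight $2^{2j+x_{u,j}}\le K$ and an edge of weight $KN_1>K$. Only level-one nodes meet edges of both kinds. Thus $\pi u$ has level one, and the first weight gives
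$$y_{\pi u,j}=x_{u,j}.$$
For $i<h$, a level-$i$ node meets exactly one edge of weight $KN_i$, namely the edge to its parent. By induction, $\pi$ maps the ancestors of $u$ to the corresponding ancestors of $\pi u$.

Restrict $\pi$ to the nodes that have an intact slot below them. This restriction is injective and preserves levels and parents. All nodes at a given level have the same number of children, so it extends, from the roots downward, to some $\gamma\in\Gamma$. The words $\gamma x$ and $y$ agree on the image of every intact slot. ∎

### A.5 Proofs of Propositions 5 and 6

We use three observations in both proofs.

First, the vertices can be named so that **each query to $G_x$ depends on at most one bit of $x$**. Fix the names of the skeleton nodes and of all subdivision vertices. Reserve $K/4^j$ leaf names for slot $(u,j)$, leaving half of them isolated when its bit is one. The $K$ subdivision vertices of the slot are adjacent to $u$ for both values of the bit. Only their edges to the reserved leaves change. Thus the neighborhood of any vertex depends on at most one bit. We sort adjacency lists by name.

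Second, Proposition 4 and (1) give
$$d(G_x,G_y)\le\varepsilon n\quad\Longrightarrow\quad \min_{\gamma\in\Gamma}\mathrm{Ham}(\gamma x,y)\le16(h+2)\varepsilon N. \tag{4}$$

Third, the binary entropy of $1/25$ is less than $0.243$. Hence, for every $L$,
$$\sum_{i\le L/25}\binom Li\le2^{0.243L}. \tag{5}$$

*Proof of Proposition 5.* Take $h=r+2$, so that $16(h+2)\varepsilon\le1/25$. By (4), (5), and the bound on $|\Gamma|$, each $x$ has at most $2^{N/2}$ words $y$ with $d(G_x,G_y)\le\varepsilon n$.

Choose a matrix over $\mathbb F_2$ with $\lfloor N/4\rfloor$ rows and $N$ columns in which any set of at most $N/25$ columns is linearly independent. Such a matrix exists for large $N$. Indeed, by (5), a uniform matrix fails with probability at most $2^{0.243N-\lfloor N/4\rfloor}<1$.

Let $\mathcal L$ be its row space. Then $|\mathcal L|\le2^{N/4}$, and a uniform word of $\mathcal L$ is uniform on any set of at most $N/25$ coordinates. For each large $n$, let the $n$-vertex members of $\mathcal P$ be the graphs isomorphic to some $G_x$ with $x\in\mathcal L$.

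If $y$ is uniform in $\{0,1\}^N$, then $G_y$ fails to be $\varepsilon$-far from $\mathcal P$ with probability at most
$$2^{N/4}\,2^{N/2}\,2^{-N}=2^{-N/4}.$$

An algorithm making at most $N/25$ queries can be simulated by a randomized decision tree that reads at most $N/25$ bits. Every branch has the same probability under a uniform word of $\mathcal L$ as under a uniform word of $\{0,1\}^N$. The two acceptance probabilities are therefore equal. A tester would have to make the first at least $2/3$ and the second at most $1/3+2^{-N/4}$, which is impossible.

Every tester thus needs more than
$$\frac N{25}\ge\frac{n}{50(h+2)K}$$
queries. Finally, $K\le(\log^{(r+1)}n)^{O_r(1)}=o(\log^{(r)}n)$, which proves the claim. ∎

*Proof of Proposition 6.* Take $h=2$. Then $8\log n\le N_2\le16\log n$ and $K\le2N_2^{32}$, so $m=\Omega(n/\log^{33}n)$.

Choose independent uniform words $z_1,\dots,z_m\in\{0,1\}^{N_2}$, one for each tree. Fix $p\ne p'$. By (5) and the bound on the automorphisms of one tree, the probability that some automorphism brings $z_p$ within Hamming distance $N_2/25$ of $z_{p'}$ is at most
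$$2^{N_2/4}\,2^{N_2/4}\,2^{-N_2}\le n^{-4}.$$
We can therefore fix the words so that this happens for no pair. Put $x=(z_1,\dots,z_m)$ and $G^*=G_x$.

Consider two distributions on $y$. In the first, assign these $m$ words to the trees in uniformly random order. Then $G_y\cong G^*$. In the second, choose $m/2$ of the words uniformly, take each twice, and assign them in uniformly random order.

In the second case, fix any $\gamma\in\Gamma$. Two trees carrying the same word of $y$ are compared with automorphic images of two distinct words of $x$. By the triangle inequality, those two trees contain more than $N_2/25$ disagreements in total. Hence $\mathrm{Ham}(\gamma x,y)>N/50$. Since $64\varepsilon<1/50$, implication (4) shows that $G_y$ is $\varepsilon$-far from $G^*$.

Strengthen each query so that it reveals the entire word of the tree it touches. Both distributions are exchangeable over trees, so an algorithm making $q\le m$ queries may be assumed to inspect the first $q$ trees.

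Under the first distribution, it sees a uniform sequence of distinct words. Under the second, it sees the same distribution conditional on no repetition. A repetition has probability at most $\binom q2/(m-1)\le q^2/m$. A tester must separate the acceptance probabilities by $1/3$, so
$$q\ge\sqrt{m/3}\ge\sqrt n/(\log n)^{17}$$
for large $n$. ∎

### A.6 Proof of Proposition 7

*Proof.* For the lower bound, take $r=\lfloor1/(2000\varepsilon)\rfloor\ge1$. Then $400(r+4)\le2000r\le1/\varepsilon$, so Proposition 5 applies.

For the upper bound, run the procedure of Section 2.3 with accuracy $\varepsilon/6$. By Markov's inequality, $d(G,\widehat G)\le\varepsilon n/2$ with probability at least $2/3$. Accept exactly when some $n$-vertex member of $\mathcal P$ is within distance $\varepsilon n/2$ of $\widehat G$. On that event, the triangle inequality shows that we accept members of $\mathcal P$ and reject $\varepsilon$-far graphs.

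The number of iterations of the logarithm in Proposition 3 is
$$2\lceil48a/\varepsilon\rceil+1\le100a/\varepsilon.$$
For large $n$, increasing this number only weakens the query bound. Taking $a=3$ gives the planar case. ∎

## B Additional Theoretical Results

The radius in Proposition 2 must grow at least linearly in $1/\varepsilon$. Let $n$ be a multiple of $2R+2$ with $n>2R+2$. Let $G$ be a disjoint union of cycles of length $2R+2$, and let $H$ be a cycle of length $n$.

Every $R$-ball in either graph is a path on $2R+1$ vertices rooted at its center. A common subgraph must omit an edge from every cycle of $G$. Hence
$$d(G,H)\ge\frac{n}{R+1},$$
although all neighborhoods of radius $R$ match exactly.
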